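# The exact order of mixing at the uniqueness threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Glauber dynamics for the hard-core and Ising models at the tree uniqueness threshold mixes in $O(n^{3/2})$ steps on every $n$-vertex graph of fixed maximum degree. This matches the known lower bounds with no logarithmic loss. The best previous upper bounds had exponent greater than $2$. Our upper bound also holds for general critical antiferromagnetic two-spin systems. At distance $\delta\ge n^{-1/2}$ below the threshold we obtain the optimal bound $O((n/\delta)\log(2n\delta^2))$.

## 1. Introduction

### 1.1 Setting

Fix $\Delta\ge3$ and put $d=\Delta-1$. A two-spin system on a graph is the measure
$$\mu(\sigma)\propto\lambda^{\sum_v\sigma_v}\prod_{uv\in E}B(\sigma_u,\sigma_v),\qquad \sigma\in\{0,1\}^V,$$
where $B(1,1)=\beta$, $B(0,0)=\gamma$ and $B(0,1)=B(1,0)=1$. We treat two families, each with a sign $\varsigma$.

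* **(A)** Antiferromagnetic systems: $0\le\beta\le\gamma$, $\beta\gamma<1$ and $\gamma,\lambda>0$. Here $\varsigma=-1$. The hard-core model is $\beta=0$, $\gamma=1$.
* **(F)** The zero-field ferromagnetic Ising model: $\beta=\gamma>1$ and $\lambda=1$. Here $\varsigma=+1$.

Put
$$g(\ell)=\log\frac{\beta e^\ell+1}{e^\ell+\gamma},\qquad a(\ell)=\varsigma g'(\ell)=\frac{|1-\beta\gamma|}{1+\beta\gamma+\beta e^\ell+\gamma e^{-\ell}}.$$
Let $\ell_*$ solve $\ell=\log\lambda+d\,g(\ell)$. The solution is unique in (A), and we take $\ell_*=0$ in (F). The *slack* is
$$\delta=1-d\,a(\ell_*).$$
The triple $(\beta,\gamma,\lambda)$ is *critical* if $\delta=0$. For the hard-core model this means $\lambda=\lambda_c=d^d/(d-1)^{d+1}$, and nearby $\delta\asymp\lambda_c-\lambda$.

Fix a critical triple $(\beta_c,\gamma_c,\lambda_c)$. Nearby triples are always taken in the same family, with $\beta=0$ if $\beta_c=0$. A graph is *admissible* if it has maximum degree at most $\Delta$. In case (A) with $\gamma_c>1$, where uniqueness is not monotone in the degree, we also require it to be $\Delta$-regular.

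Glauber dynamics resamples one uniformly chosen vertex at each step. We write $t_{\rm mix}$ for its worst-start total variation mixing time.

### 1.2 Previous results

Chen, Chen, Yin and Zhang [CCYZ] proved polynomial mixing for the critical hard-core and Ising models and asked for the gap between upper and lower bounds to be closed. Polynomial bounds for the ferromagnetic Ising model also appear in [BBD, PS], and Chen and Jiang [CJ] improved the hard-core exponent. To our knowledge, the best bounds at criticality for fixed $\Delta$ are the following.

| Model | Upper bound | Worst-case lower bound |
|---|---|---|
| Hard-core | $\tilde O(n^{2+1/(\Delta-2)})$ [JLY] | $\Omega(n^{3/2})$ [JLY] |
| Ising | $\tilde O(n^{2+2/(\Delta-2)})$ on regular graphs [B+]; see also [P] | $\Omega(n^{3/2})$ [CCYZ] |
| General (A) | $O(n^{4+2\sqrt2+O(1/\Delta)})$ [CJMYZ] | |

### 1.3 New results

Write $\operatorname{Ent}_\mu f=\mathbb E f\log f-\mathbb Ef\log\mathbb Ef$ and $\mathcal D_\mu(f)=\sum_v\mathbb E\operatorname{Ent}(f\mid\sigma_{V\setminus v})$. Put $\delta_\pm=\max(\pm\delta,0)$.

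**Theorem 1.1.** *Fix $\Delta$ and a critical triple. There are a constant $C$ and a neighbourhood of the triple in which the following holds. For every admissible $n$-vertex graph and every feasible pinning, with $\tau=\max(|\delta|,n^{-1/2})$,*
$$\operatorname{Ent}_\mu f\le \frac{C e^{Cn\delta_-^2}}{\tau}\,\mathcal D_\mu(f)\quad\text{for all }f\ge0,\tag{1.1}$$
$$t_{\rm mix}\le\frac{Cn\,e^{Cn\delta_-^2}}{\tau}\,\log(2n\tau^2).\tag{1.2}$$
*In particular, $t_{\rm mix}=O(n^{3/2})$ throughout the window $|\delta|=O(n^{-1/2})$.*

**Corollary 1.2.** *Consider the hard-core model, or the zero-field Ising model of either sign, on $n$-vertex graphs of maximum degree at most $\Delta$.*

1. *At criticality the worst-case mixing time is $\Theta(n^{3/2})$.*
2. *For $n^{-1/2}\le\delta\le\delta_0(\Delta)$, the worst case over graphs and pinnings is $\Theta((n/\delta)\log(2n\delta^2))$.*

These are the orders found by Ding, Lubetzky and Peres [DLP] for the Curie–Weiss model. Our constants depend on $\Delta$, whereas several of the earlier bounds are uniform in $\Delta$.

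### 1.4 Method

In the localization method of Chen and Eldan [CE], one observes the configuration with increasing precision $s$. The loss in entropy is a factor $\exp\int\chi(s)\,ds$, where $\chi(s)$ bounds the posterior covariance. A bound $\chi(s)\le A/s$ therefore costs $\delta^{-A}$. The covariance evolution equation (see [AKV]) suggests that $A=1$ is correct on average, but worst-case bounds for the usual schemes have $A>1$.

We construct observations for which *every* outcome has $A=1+o(1)$. They are weak one-bit measurements of stars centred on a sparse set. For either value of a bit, its first-order effect on criticality vanishes and its second-order effect has exactly the required size. Sparsity prevents different bits from cancelling each other. By changing the sparse set with the scale, we make the errors summable.

Sections 2–4 use this to prove (1.1) with constant $C/\delta$ for $\delta>0$. Section 5 passes through the critical point and removes the logarithm there.

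Throughout, $c,C>0$ depend only on $\Delta$ and the fixed critical triple. We shrink the neighbourhood of that triple as needed.

## 2. Computation trees

### 2.1 Heating

The function $a$ is log-concave. Put $\theta=(\log a)'(\ell_*)$, which is $0$ in case (F). In case (A), $a(\ell)=\hat a(g(\ell))$, where
$$\hat a(z)=\frac{(1-\gamma e^z)(1-\beta e^{-z})}{1-\beta\gamma},\qquad \hat a''<0.$$
At $z_*=g(\ell_*)$ we have
$$\partial_z\log\big[a(\log\lambda+dz)\,\hat a(z)\big]=\theta\big(d-1/a(\ell_*)\big)=O(|\delta|).\tag{2.1}$$

*Heating for time $s$* replaces $(\beta,\gamma)$ by $e^{-\varsigma s}(\beta,\gamma)$. Near the critical triple,
$$c\le \partial_s\delta\le C.\tag{2.2}$$
In (F) this follows from $\delta=1-d(\beta-1)/(\beta+1)$. In (A), use $(1-\delta)^2=d^2a(\log\lambda+dz_*)\hat a(z_*)$. By (2.1), the motion of $z_*$ has no first-order effect at criticality. At fixed arguments, both $1/a$ and
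$$1/\hat a(z)=(1-\gamma e^z)^{-1}+(1-\beta e^{-z})^{-1}-1$$
have positive $s$-derivative. This proves (2.2).

In particular, each triple is within $O(|\delta|)$ of a critical one. Smooth identities proved for $\delta=0$ therefore hold in general up to $O(|\delta|)$.

### 2.2 Trees with marked stars

Delete the pinned vertices. An edge from $u$ to a deleted vertex of spin $b$ leaves a *boundary factor* $B(b,\sigma_u)$. When $\beta=0$, we always delete vertices forced to $0$ as well. Let $G$ be the remaining graph.

A vertex is *$r$-regular* if its ball of radius $r$ induces a tree whose vertices all have degree $\Delta$ in $G$. A set $U$ is *$r$-sparse* if its vertices are $r$-regular and at mutual distance greater than $2r$. For such a set, with $r\ge2$, and for $h\in\mathbb R^U$ with small entries, define
$$\phi_w=\sum_{u\sim w}(\sigma_w+\varsigma\sigma_u),\qquad Z(h)=\mathbb E_\mu\prod_{w\in U}(1+h_w\phi_w),\qquad \mu^h=\frac{\mu\prod_{w}(1+h_w\phi_w)}{Z(h)}.$$

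An *instance* is obtained from $\mu^h$ by deleting further vertices, with cut edges leaving boundary factors. The factor $1+h_w\phi_w$ is discarded when $w$ is deleted. Otherwise, deleted neighbours of $w$ count as $0$ in $\phi_w$. Distances and regularity always refer to $G$.

We use Weitz's recursion [W]. Let $v\notin U$ have remaining neighbours $u_1,\dots,u_k$, listed in a fixed global order in which $U$ comes last. Delete $v$. Let $Z_i$ be the partition function when the edges to $u_1,\dots,u_i$ leave $B(1,\cdot)$ and the others leave $B(0,\cdot)$. The log-odds of $v$ is the sum of $\log\lambda$, its boundary terms, and $\sum_i\log(Z_i/Z_{i-1})$.

We create a child $x$ with *label* $u_i$ and define its *message* $\ell_x$ by $g(\ell_x)=\log(Z_i/Z_{i-1})$. Its instance has the factors common to $Z_i$ and $Z_{i-1}$, with no factor on the edge $vu_i$. If $u_i\notin U$, then $\ell_x$ is the log-odds of $u_i$ in this instance, and we recurse.

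If $u_i=w\in U$, we call $x$ *marked*. Then $i=k$, and in $Z_k$ we count $v$ as $1$ in $\phi_w$. Thus
$$g(\ell_x)=g(\ell^0)+\log\frac{1+h_w\psi_1}{1+h_w\psi_0}.\tag{2.3}$$
Here $\ell^0$ is the log-odds of $w$ in the child instance, and $\psi_b$ is the mean of $\phi_w$ when $v$ counts as $b$ on the edge $vw$. Both are computed without the factor $1+h_w\phi_w$. We expand $\ell^0$ by Weitz's recursion *averaged over all orders* of the remaining neighbours of $w$, with separate children for each order.

For a neighbour $u$ of $w$, the probability $\Pr(\sigma_u=1\mid\sigma_w=0)$ is determined by the message of $u$ in any order where $u$ is first. Likewise $\Pr(\sigma_u=1\mid\sigma_w=1)$ is determined by its message in any order where $u$ is last. Averaging over those orders expresses $\psi_b$, and hence $\ell_x$, as a smooth function of the child messages and $h_w$. When children with equal labels have equal messages, this function agrees with the usual computation on a tree.

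A *computation tree* consists of any child $o$ produced by this procedure, from any instance, together with its descendants. It is finite and has bounded degree. Labels along a downward path form a self-avoiding walk. All messages lie in a fixed compact interval $I$.

For a child $y$ of $x$, put $Q(x,y)=1/d$ if $x$ is unmarked. Put $Q(x,y)=1/(d\,k!)$ if $x$ is marked and has $k$ child labels. Thus each child label has total weight $1/d$. Call $x$ *full* if $Q1(x)=1$, and a *defect* otherwise. Let $h_x=h_w$ if $x$ is marked with label $w$, and $h_x=0$ otherwise. Then
$$\ell_x=F_x((\ell_y)_y,h_x),\qquad F_x((\ell_y)_y,0)=b_x+d\sum_yQ(x,y)g(\ell_y).$$
The $F_x$ come from a finite list of smooth functions, and $b_x=\log\lambda$ at full nodes. Define
$$m_x=\min(1,|\ell_x-\ell_*|),\qquad \zeta_x=\begin{cases}\max_{y\text{ child of }x}m_y&x\text{ full},\\1&x\text{ a defect}.\end{cases}$$

Sparsity has two consequences.

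**(S1)** Distinct marked nodes are at tree distance greater than $2r$. Otherwise a closest pair would project to a non-backtracking walk of length at most $2r$ with both ends in $U$, which is impossible.

**(S2)** Let $N_j$ be the set of nodes whose labels are within distance $j\le r$ of $U$. Then $Q^k1_{N_j}\le3d^{2j-r}$ for $k\ge r$. Indeed, a walk of length $r-j$ ending within distance $j$ of $w\in U$ stays in the tree ball of radius $r$ about $w$, and its starting point determines $w$. So there are at most $3d^j$ such non-backtracking walks from any vertex.

### 2.3 Contraction and stability

We use the potential of Li, Lu and Yin [LLY] in a mean-square form, in the spirit of [SSSY].

**Lemma 2.1.** *For arbitrary child messages in $I$, and $\ell_x=F_x((\ell_y)_y,0)$,*
$$d^2a(\ell_x)\sum_yQ(x,y)a(\ell_y)\le1-c\zeta_x^2-c\delta_++C\delta_-.$$

*Proof.* In (F), use $d\,a(\ell)\le(1-\delta)(1-c\min(1,\ell^2))$, and $Q1\le1-1/d$ at defects.

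In (A), first let $x$ be full. The logarithm of the left side is uniformly strictly concave in the variables $z_y=g(\ell_y)$. At $z_y\equiv z_*$ its value is $2\log(1-\delta)$, and its gradient is $O(|\delta|)$ by (2.1). This gives the bound.

For a defect, compactness reduces the claim to showing that the left side is less than $1$ at the fixed critical triple. Add a dummy child for each cut or missing edge, with $z$ equal to that edge's contribution to the log-odds. This is $\log\beta$ or $-\log\gamma$ for a cut edge and $0$ for a missing edge. Admissibility gives $\hat a(z)\ge0$. By concavity the completed expression is at most $1$, with equality only if all $z=z_*$. In that case removing the dummy terms strictly decreases it. ∎

Let $\Phi(\ell)=\int_{\ell_*}^\ell\sqrt a$.

**Lemma 2.2.** *Let $\ell,\ell'$ be $I$-valued functions on a computation tree. Suppose each satisfies the recursion $F_x(\cdot,0)$ with error at most $\mathcal E_x$ at every node $x$. If $0<t\le1/2$ and $t\ge\delta_-$, then*
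$$|\ell_o-\ell'_o|\le C\sqrt t+C\sum_{k\ge0}(1-t)^k\sqrt{Q^k\mathcal E^2(o)}.$$

*Proof.* Put $D_x=|\Phi(\ell_x)-\Phi(\ell_x')|$ and $M=\sqrt{QD^2(x)}$. Interpolate the child messages linearly in $\Phi$-coordinates. The average of $\zeta_x^2$ along this segment is at least $cM^2$. Cauchy–Schwarz and Lemma 2.1 give
$$D_x\le(1+Ct-cM^2)M+C\mathcal E_x\le(1-t)M+Ct^{3/2}+C\mathcal E_x.$$
Iterate, using Minkowski's inequality. ∎

## 3. A covariance bound with the sharp constant

In this section $r$ is large, $U$ is $r$-sparse, and
$$0\le\delta\le\varepsilon,\qquad \|h\|_\infty\le\varepsilon,\qquad\text{where }\varepsilon=d^{-r}.$$
Constants do not depend on $r$.

### 3.1 The influence walk

On a computation tree define
$$P(x,y)=\sqrt{\frac{a(\ell_x)}{a(\ell_y)}}\left|\frac{\partial F_x}{\partial\ell_y}\right|,\qquad \kappa_x=1-P1(x).$$
All the partial derivatives here have sign $\varsigma$. Let $W(x)$ be the product of $P$ along the path from $o$ to $x$. Telescoping gives
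$$\sum_xW(x)\kappa_x=1.\tag{3.1}$$
Write $\langle f,f'\rangle=\sum_xW(x)f(x)f'(x)$, with norm $\|\cdot\|$, and put
$$T=\sum_xW(x),\qquad K=\sum_xW(x)\zeta_x^2,\qquad S=\sum_xW(x)h_x^2.$$

The observable $\phi_w$ was chosen for the following cancellation. At a full marked node, with $\delta=0$, $h_x=0$ and all child messages equal to $\ell_*$,
$$\partial_hF_x=2\Delta,\qquad\partial_h\kappa_x=0.\tag{3.2}$$
To see this, give all children the message $\ell_*+u$. To first order in $h$, the factor $1+h\phi_w$ is a field $\Delta h$ at $w$ and a field $\varsigma h$ at each neighbour. Hence
$$F_x=\tilde\ell+h/a(\tilde\ell)+O(h^2),\qquad\tilde\ell=\log\lambda+\Delta h+d\,g(\ell_*+u+\varsigma h).$$
At $u=0$, to first order, $F_x=\ell_*+2\Delta h$ and $|\partial_uF_x|=1+(\varsigma-d)\theta h$. So $P1(x)=1+(1+\varsigma)\theta h+O(h^2)$. In both families $(1+\varsigma)\theta=0$.

We have the following local estimates:
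$$P(x,y)\ge c,\qquad |P(x,y)-Q(x,y)|\le C(\zeta_x+|h_x|+\delta),\tag{3.3}$$
$$m\le Pm+C(|h|+\zeta^2+\delta),\tag{3.4}$$
$$\kappa_x\ge c(\zeta_x^2+\delta)-Ch_x^2,\tag{3.5}$$
$$(Pf)^2\le(1+C\varepsilon)\,Qf^2.\tag{3.6}$$
The first two follow from Taylor expansion. When $h_x=0$, the left side of Lemma 2.1 equals $\sum_yP(x,y)^2/Q(x,y)$, so Cauchy–Schwarz gives the last two. Turning on $h_x$ changes $P(x,\cdot)$ by a factor $1+O(|h_x|)$. By (3.2), it changes $\kappa_x$ by only $O(|h_x|(\zeta_x+\delta)+h_x^2)$. This proves (3.5) and (3.6) in general.

### 3.2 The effect of one star

Let $\psi(u)$ be the mean of $\phi_w$ on a star whose $\Delta$ leaves each send the message $\ell_*+u$ to the centre $w$. In any instance without the factor $1+h_w\phi_w$,
$$\mathbb E\phi_w=\Delta p+\varsigma\big(pM_1+(1-p)M_0\big),\tag{3.7}$$
where $p=\Pr(\sigma_w=1)$ and $M_b=\sum_{u\sim w}\Pr(\sigma_u=1\mid\sigma_w=b)$. Since $|M_1-M_0|<\Delta$, the derivative of (3.7) in each child message is nonzero and has sign $\varsigma$. Define
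$$\Gamma=2\Delta\,\varsigma\,\psi'(0)>0.$$

Let $z=z_0$ be marked, with successive ancestors $z_1,\dots,z_J$, where $1\le J\le r$. Call these nodes the *chain* of $z$, and call their other children its *side nodes*. Put $b(z)=1$ if the chain contains a defect. Otherwise let $b(z)$ be the maximum of $m$ over the side nodes.

**Lemma 3.1.** *With $h=h_z$,*
$$\frac1{W(z)}\sum_{j=0}^JW(z_j)\kappa_{z_j}\ge(\Gamma-Ce^{-cJ})h^2-C^J|h|\big(b(z)+h^2+\delta\big).$$

*Proof.* Call the left side $\mathcal K$. By (S1), only $z$ is marked in the chain. So $\mathcal K\ge-Ch^2$ by (3.5), which settles the case of a defect.

Otherwise $\mathcal K$ is a smooth function of $h$, the side messages and the parameters. Its derivatives of order at most three are bounded by $C^J$, and it is nonnegative at $h=0$. Subtract its value at $h=0$. At a cost $C^J|h|(b(z)+\delta)$, we may then assume that $\delta=0$ and that all side messages equal $\ell_*$.

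By telescoping,
$$\mathcal K=\frac{W(z_J)}{W(z)}(1-\mathcal T),\qquad\mathcal T=\sum_{y\text{ side}}\frac{W(y)}{W(z_J)}.$$
To compute $\mathcal T$, give each side child of $z_j$ the message $\ell_*+\varsigma^ju$. All terms in the chain rule then have the same sign, so at $u=0$
$$\mathcal T=\sqrt{d\,a(\ell_{z_J})}\;|\partial_u\ell_{z_J}|.$$

Now $\ell_{z_J}$ is the root log-odds of an actual spin system on a tree with one extra factor $1+h\phi_w$. Without that factor, let $\ell^0(u)$ be the root log-odds, and let $\psi_b(u)$ be the mean of $\phi_w$ given root spin $b$. Put $\psi_-=\psi_1-\psi_0$ and $\psi_+=(\psi_1+\psi_0)/2$. Then
$$\ell_{z_J}=\ell^0+\log\frac{1+h\psi_1}{1+h\psi_0}=\ell^0+h\psi_--h^2\psi_-\psi_++O(|h|^3).$$
At $u=0$ we have $\ell^0=\ell_*$ and $(\ell^0)'=\varsigma^{J+1}$. Therefore
$$\log\mathcal T=(h-h^2\psi_+)\Big(\frac\theta2\psi_-+\varsigma^{J+1}\psi_-'\Big)-h^2\varsigma^{J+1}\psi_-\psi_+'+O\big(h^2(\psi_-^2+\psi_-'^2)+C^J|h|^3\big).$$

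Three facts evaluate this expression.

* Each $\kappa_{z_j}$ has zero derivative at $h=0$. For $j=0$ this is (3.2). For $j\ge1$ it holds because $\kappa_{z_j}\ge0$, with equality at $h=0$. Hence $\frac\theta2\psi_-+\varsigma^{J+1}\psi_-'=0$.
* By (3.2), $\psi_-=\partial_h\ell_{z_J}=2\Delta(\varsigma/d)^J$. So $\psi_-'=O(d^{-J})$ as well.
* We have $\psi_+'=\psi'(0)+O(e^{-cJ})$. Indeed, fix the root spin and pass messages down the chain. Since $a$ is bounded away from $1$ on bounded intervals, the message from $z_j$ to $z_{j-1}$ and its $u$-derivative are within $O(e^{-c(J-j)})$ of $\ell_*$ and $\varsigma^{j+1}$. Take $j=1$.

Thus $1-\mathcal T=d^{-J}(\Gamma+O(e^{-cJ}))h^2+O(C^J|h|^3)$. Finally, $W(z_J)/W(z)=d^J+O(C^J|h|)$. ∎

### 3.3 Different stars do not cancel

**Lemma 3.2.** *Every computation tree satisfies $\Gamma S\le1+e^{-cr}$ and $K+\delta T\le C$.*

*Proof.* By (3.1) and (3.5),
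$$K+\delta T\le C(1+S).\tag{3.8}$$
Take $J=\lfloor c_1r\rfloor$, with $c_1$ so small that $J+1\le r/100$ and the factor $C^J$ in Lemma 3.1 is at most $d^{r/100}$. Put $L=\lceil d^{r/10}\rceil$ and $\alpha=d^{-0.49r}$.

By (3.6) and (S2), $P^k1\le2$ for $k\le L$, and $P^k1_{N_{J+1}}\le C\alpha$ for $r\le k\le L$. Also $\langle1,P^kf\rangle\le\langle1,f\rangle$ for $f\ge0$. Cauchy–Schwarz gives $\|P^kf\|\le C\|f\|$ for $k\le L$, and
$$\|P^kf\|\le C\sqrt\alpha\,\|f\|\qquad\text{if }r\le k\le L\text{ and }\operatorname{supp}f\subseteq N_{J+1}.\tag{3.9}$$

Nodes of depth less than $r$ have total weight at most $2r$. The remaining marked nodes have disjoint chains and disjoint side nodes, by (S1). Unmarked nodes have $\kappa\ge0$. Summing Lemma 3.1 in (3.1) gives
$$1\ge(\Gamma-Ce^{-cJ})S-Cr\varepsilon^2-d^{r/100}\big(X+\varepsilon S+\delta\sqrt{TS}\big),\tag{3.10}$$
where $X=\sum_zW(z)|h_z|b(z)$, summed over marked nodes of depth at least $r$.

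It remains to bound $X$. For a side node $y$ of $z$, put $f(y)=|h_z|W(z)/W(y)$, and put $f=0$ elsewhere. If $y$ is a child of $z_j$, then $W(z)\le2W(z_j)\le CW(y)$. Hence
$$f\le C\varepsilon,\qquad\|f\|^2\le CrS,\qquad X\le2\varepsilon K+\langle f,m\rangle.$$
Iterate (3.4) $j$ times and average over $0\le j<L$:
$$\langle f,m\rangle\le\Big\langle\frac1L\sum_{j<L}P^{*j}f,\ m\Big\rangle+C\sum_{i<L}\big\langle f,P^i(|h|+\zeta^2+\delta)\big\rangle.\tag{3.11}$$
Here the adjoint $P^*$ evaluates a function at the parent, and gives $0$ at the root.

For $i\le j<L$ we have $\langle P^{*i}f,P^{*j}f\rangle\le2\langle f,P^{j-i}f\rangle$. So (3.9) yields
$$\Big\|\frac1L\sum_{j<L}P^{*j}f\Big\|^2\le C(r/L+\sqrt\alpha)\|f\|^2.$$
Also $\|m\|^2\le1+2K$. This controls the first term of (3.11).

In the second term, $\langle f,P^i|h|\rangle$ vanishes for $i<r$ by (S1). For $i\ge r$ it is at most $C\sqrt{\alpha S}\,\|f\|$ by (3.9). The other two parts are at most $C\varepsilon K$ and $C\delta\sqrt T\|f\|$. Using (3.8), we obtain
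$$X\le C\sqrt r\,\big(\sqrt{r/L}+\alpha^{1/4}+L\sqrt\alpha+L\sqrt\varepsilon\big)(1+S)\le Cr\,d^{-r/20}(1+S).$$
Now (3.10) gives $1\ge\Gamma S-e^{-cr}(1+S)$. This bounds $S$, and (3.8) bounds the rest. ∎

### 3.4 Equidistributed sparse sets

An *$r$-net* is an $r$-sparse set $U_1$ whose *weight* $\rho=d^{3r}1_{U_1}$ has the following property. Take any $16r$-regular vertex and any edge at it. Over the endpoints of the $d^{15r}$ non-backtracking walks of length $15r$ from that vertex avoiding that edge, the average of $\rho$ is within $7d^{-r}$ of $1$.

**Lemma 3.3.** *For large $r$ and any $5r$-sparse set $U_2$, there is an $r$-net $U_1$, disjoint from $U_2$, such that $U_1\cup U_2$ is $r$-sparse.*

*Proof.* Select each $r$-regular vertex independently with probability $d^{-3r}$. Keep it if no other selected vertex, and no vertex of $U_2$, lies within distance $2r$.

Consider one of the required averages. All its endpoints are $r$-regular. By the count in (S2), a fraction at most $3d^{-r}$ of them lie within distance $2r$ of $U_2$. For the others, $\mathbb E\rho\in[1-3d^{-r},1]$.

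The average depends on at most $3d^{17r}$ selections, each of which changes it by at most $3d^{-10r}$. By McDiarmid's inequality, it deviates from its mean by more than $d^{-r}$ with probability at most $2\exp(-2d^r/27)$. Each such event shares variables with at most $Cd^{34r}$ others. The Lovász local lemma applies. ∎

We regard a weight $\rho$ as a function on tree nodes through their labels.

**Lemma 3.4.** *If $\rho$ is the weight of an $r'$-net with $r'\in\{r,5r\}$, then every computation tree satisfies*
$$|\langle1,\rho\rangle-T|\le e^{-cr}T+e^{Cr}.$$

*Proof.* Call a node *good* if neither the root nor a defect lies within tree distance $100r'$ of it. Since $c\le P(x,y)\le C$ and $K\le C$, the other nodes have total weight at most $e^{Cr}$.

The label of a good node is $16r'$-regular. Indeed, every non-backtracking walk of length at most $100r'$ from that label lifts to a tree path that goes up and then down. Such a walk meets only vertices of degree $\Delta$, and visits none three times. A cycle in the ball of radius $16r'$ would contradict this, by walking to it and going around twice.

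Hence $Q^{15r'}\rho=1+O(d^{-r})$ at good nodes. For any $f$, (3.3) and Lemma 3.2 give
$$|\langle1,f-Qf\rangle|\le\|f\|_\infty\big(1+C\langle1,\zeta+|h|+\delta\rangle\big)\le C\sqrt T\,\|f\|_\infty.$$
Apply this $15r'$ times. We get $|\langle1,\rho\rangle-T|\le Cd^{-r}T+e^{Cr}\sqrt T$, which implies the claim. ∎

### 3.5 The covariance bound

**Proposition 3.5.** *Let the $r$-sparse set $U$ be the disjoint union of an $r$-net $U_1$ and a $5r$-net $U_2$, with weights $\rho_1,\rho_2$. Suppose $h^2\ge s\rho_1+t\rho_2$ on $U$, where $s,t\ge0$. Then for $w\in U_1$,*
$$d^{3r}\sum_{w'\in U_1\setminus\{w\}}|\partial_w\partial_{w'}\log Z(h)|\le\min\Big\{\frac{1+e^{-cr}}{s+t},\frac C\delta\Big\}+e^{Cr}.$$

*Proof.* Let $T_*$ be the maximum of $T$ over all computation trees. Lemmas 3.2 and 3.4 bound $\Gamma T_*$ by an expression of the stated form. So it suffices to bound the left side by $(1+e^{-cr})\Gamma T_*+e^{Cr}$.

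For a node $x$, put $\Xi(x)=\sqrt{a(\ell_x)}\sum_{w'}\rho_1(w')|\partial\ell_x/\partial h_{w'}|$. The chain rule and (3.2) give
$$\Xi\le P\Xi+\frac{2\Delta}{\sqrt d}\,\rho_1\,(1+C\zeta+C\varepsilon).$$
Iterating, and using Lemma 3.4 and $\langle\rho_1,\zeta\rangle\le d^{3r}\sqrt{TK}$, we get
$$\Xi\le\Xi_*:=(1+e^{-cr})\frac{2\Delta}{\sqrt d}T_*+e^{Cr}.$$

We have $\partial_w\log Z=\psi_w/(1+h_w\psi_w)$, where $\psi_w$ is the mean of $\phi_w$ without its own factor. Expand $w$ over all orders of its $\Delta$ neighbours. By (3.7), $\psi_w$ is a smooth function of the resulting child messages $\ell_y$. Put
$$\omega_y=\frac{|\partial\psi_w/\partial\ell_y|}{\sqrt{a(\ell_y)}}\ge c,\qquad q_y=1-P^r1(y).$$
The first $r$ levels of the tree of $y$ are unmarked, so $q_y\ge0$ and $\Xi(y)\le(1-q_y)\Xi_*$. It remains to prove
$$\sum_y\omega_y(1-q_y)\le\sqrt d\,|\psi'(0)|+e^{-cr}.\tag{3.12}$$

*Step 1: $m_y^2\le o(1)\,q_y$ as $r\to\infty$.* Nodes of depth at most $r-2$ below $y$ are full and unmarked. Lemma 2.2, with $\ell'\equiv\ell_*$ and parameter $r^{-1/2}$, gives $m_y=o(1)$. By (3.5),
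$$q_y=\sum_{i<r}P^i\kappa(y)\ge c\sum_{i<r}P^i(\zeta^2+\delta)(y).$$
Thus (3.4) gives $m_y\le P^i\zeta(y)+Cq_y$ for every $i<r$. Averaging gives $m_y\le C\sqrt{q_y/r}+Cq_y$. Hence $m_y^2\le C(1/r+m_y)q_y$.

*Step 2: children with the same label $u$ have messages within $Cd^{-r/6}$ of each other.* Compare any such child $y$ with a child $y'$ in whose order $u$ is last. Their instances differ only at the set $A$ of other neighbours of $w$. The tree of $y'$ embeds in that of $y$, preserving labels and orders.

On the tree of $y'$, both sets of messages satisfy the unperturbed recursion with error $O(\varepsilon)$, except at labels in or adjacent to $A$, where the error is $O(1)$. A path from $u$ that avoids $w$ reaches such a label only after leaving the ball of radius $r$ about $w$. So (S2) gives $Q^k\mathcal E^2(y')\le Cd^{-r}$ for all $k$. Apply Lemma 2.2 with parameter $d^{-r/3}$.

*Step 3: $\omega=\sum_y\omega_y$ is stationary at the fixed point.* Let $\delta=0$, and restrict $\omega$ to the subspace on which equal labels have equal messages. It is then a symmetric function of $\Delta$ variables. When all of them equal $\ell$, it equals $|\partial_\xi\psi|$, where we regard $\psi$ as a function of $\xi=\Phi(\ell)$. So its gradient at $\ell_*$ vanishes provided $\partial_\xi^2\psi=0$ at $\xi=0$.

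In (F) this follows from spin-flip symmetry. In (A), let $\xi'$ be the $\Phi$-coordinate of the message from $w$ back to a leaf $u$. By (2.1), $\xi'=-\xi+O(\xi^3)$. The mean of $\sigma_w-\sigma_u$ is an antisymmetric function of $(\xi,\xi')$. Hence $\psi$ is odd in $\xi$ up to $O(\xi^3)$, as needed.

Steps 2 and 3 give $\omega\le\sqrt d\,|\psi'(0)|+C\max_ym_y^2+Cd^{-r/6}$. By Step 1, $\sum_y\omega_yq_y$ absorbs the middle term. This proves (3.12). ∎

## 4. Linear dependence on the inverse slack

**Theorem 4.1.** *For all sufficiently small $\delta>0$, $\operatorname{Ent}_\mu f\le(C/\delta)\,\mathcal D_\mu(f)$.*

Normalize $f$ to be the density of a probability measure $\nu$ with respect to $\mu$. For a random observation $Y$ of $\sigma$, write $\mu_Y,\nu_Y$ for the posteriors, and put
$$H(Y)=\mathbb E_\mu\operatorname{Ent}(f\mid Y)=\mathbb E_\nu\,\mathrm{KL}(\nu_Y\|\mu_Y).$$
We use three standard consequences of the chain rule (see [CE, CCYZ]). First, $\operatorname{Ent}_\mu f-H(Y)$ is the divergence between the laws of $Y$ under $\nu$ and $\mu$. Second, $H(Y,Y')\le H(Y')$. Third,
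$$\mathbb E_\mu\,\mathcal D_{\mu_Y}(f)\le\mathcal D_\mu(f),\tag{4.1}$$
and this holds separately for the term of each vertex. Write $\mathsf d(x,x')=x\log(x/x')-x+x'$.

### 4.1 The observations

Put $r_k=5^kr_0$ and $t_k=e^{-Ar_k}$, where $A$ and $r_0$ are large constants. Given $0<\delta\le t_0$, choose $N$ with $t_{N+1}<\delta\le t_N$. Lemma 3.3 successively provides $r_k$-nets $U_k$, for $k=N+1,N,\dots,0$, such that each disjoint union $U_k\cup U_{k+1}$ is $r_k$-sparse.

The observation $Y_k(s)$ consists of one sign $y_w$ for each $w\in U_k$. Given $\sigma$, all signs are independent, with
$$\Pr(y_w\mid\sigma)=\tfrac12\big(1+y_w\sqrt{s\,d^{3r_k}}\;\phi_w(\sigma)\big).$$
Put $Y_k=Y_k(t_k)$ for $k\le N$. Put $Y_{N+1}=Y_{N+1}(0)$, which carries no information.

Fix $k\le N$ and write $r=r_k$ and $R=d^{3r}$. Let $t=t_{k+1}$ if $k<N$, and $t=0$ if $k=N$. For $0<s\le t_k$, let $H(s)=H(Y_{k+1},Y_k(s))$. We claim that
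$$-H'(s)\le H(s)\cdot\begin{cases}(1+e^{-cr})/(s+t)&\text{if }s+t\ge\delta,\\ C/\delta&\text{otherwise}.\end{cases}\tag{4.2}$$

For every outcome $y$, the posterior $\mu_y$ is $\mu^h$ with $h^2=s\rho_k+t\rho_{k+1}$, where $\rho_j$ is the weight of $U_j$. For large $A$ we have $\|h\|_\infty\le\varepsilon/2$ and $\delta\le\varepsilon=d^{-r}$. For $w\in U_k$ define
$$\tilde\phi_w=\frac{\phi_w}{1+h_w\phi_w},\qquad D_w=\mathbb E_{\nu_y}\tilde\phi_w-\mathbb E_{\mu_y}\tilde\phi_w.$$

Let $p,q$ be the laws of the observation under $\nu,\mu$, and let $y^w$ be $y$ with one sign flipped. Both laws satisfy $\partial_sp(y)=\frac1{4s}\sum_{w\in U_k}(p(y)-p(y^w))$. Moreover $p(y^w)/p(y)=1-2h_w\mathbb E_{\nu_y}\tilde\phi_w$, and similarly for $q$. Differentiating $\mathrm{KL}(p\|q)$ gives
$$-H'(s)=\frac1{4s}\sum_{w\in U_k}\mathbb E_p\,\mathsf d\Big(\frac{p(y^w)}{p(y)},\frac{q(y^w)}{q(y)}\Big)\le(1+C\varepsilon)\frac R2\,\mathbb E_p|D|^2.\tag{4.3}$$

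Let $\bar s=\max(s+t,\delta)\le2t_k$. Consider $v\in\mathbb R^{U_k}$ with $\|v\|_\infty\le CR\bar s$. Then $(h_w+v_w)^2\ge R(s-C\varepsilon\bar s)$ on $U_k$. So Proposition 3.5 applies at $h+v$, with $(s-C\varepsilon\bar s)_+$ in place of $s$. For large $A$, its additive term $e^{Cr}$ is at most $e^{-r}/\bar s$.

The diagonal entries of the Hessian of $\log Z$ are nonpositive, because $Z$ is multi-affine. Hence, for all such $v$, the Hessian in the coordinates $U_k$ is at most $\chi/R$ times the identity. Here $\chi\ge1/\bar s$ has the form of the factor in (4.2).

Apply the variational formula for divergence to the test function $\sum_w\log(1+v_w\tilde\phi_w)$:
$$\mathrm{KL}(\nu_y\|\mu_y)\ge\mathbb E_{\nu_y}\sum_w\log(1+v_w\tilde\phi_w)-\log\frac{Z(h+v)}{Z(h)}\ge v\cdot D-\Big(C+\frac\chi{2R}\Big)|v|^2.$$
The choice $v=RD/\chi$ is allowed, since $|D_w|\le C$. It gives $\frac R2|D|^2\le(1+CR\bar s)\chi\,\mathrm{KL}(\nu_y\|\mu_y)$. Together with (4.3), this proves (4.2).

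Integrate (4.2), and then discard the older observation. With $\eta_k=e^{-cr_k}$,
$$\operatorname{Ent}_\mu f\le C(t_N/\delta)^{1+\eta_N}H(Y_N),\qquad H(Y_{k+1})\le(1+t_k/t_{k+1})^{1+\eta_k}H(Y_k)\quad(k<N).$$
Both $\sum_k\eta_k\log(1/t_{k+1})$ and $\sum_kt_{k+1}/t_k$ converge. The product therefore telescopes to
$$\operatorname{Ent}_\mu f\le(C/\delta)\,H(Y_0).\tag{4.4}$$

### 4.2 Finishing at a constant scale

By (4.1) and (4.4), it remains to show that every posterior $\pi=\mu_{Y_0}$ satisfies $\operatorname{Ent}_\pi f\le C\mathcal D_\pi(f)$. We use the shattering argument of Chen, Liu and Vigoda [CLV].

Here $h^2=t_0\rho_0$, with $t_0$ and $r_0$ fixed. Lemmas 3.2 and 3.4 give $T\le C$ for every computation tree. Partition the vertices into *blocks*: the stars centred on $U_0$, and the remaining singletons. Conditioning on any set of blocks gives an instance $\pi'$.

Let $f_j$ be a function of block $j$ with $|f_j|\le1$. For any possible state $\alpha$ of block $i$, we claim that
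$$\sum_j\big|\mathbb E_{\pi'}[f_j\mid\sigma_i=\alpha]-\mathbb E_{\pi'}f_j\big|\le C.\tag{4.5}$$
For $j\ne i$, the difference is the derivative of $\log\pi'(\sigma_i=\alpha)$ under the tilt $e^{uf_j}$ at $u=0$. This logarithm is a smooth function of boundedly many messages: remove the star factor of block $i$, if any, and expose its spins one at a time, centre first.

The tilt changes the recursion only at nodes labelled by the singleton $j$, or by the centre of the star $j$. At such a node the direct derivative is bounded, and the child instances do not contain the tilted factor. So the $j$th term is at most a constant times the total $W$-weight of those nodes. Summing over $j$ and using $T\le C$ proves (4.5).

For arbitrary block functions $f_j$, expose the blocks in decreasing order of $\|f_j\|_\infty$. By (4.5), the $i$th martingale increment of $\sum_jf_j$ is at most $C\|f_i\|_\infty$ in absolute value. Hoeffding's lemma gives
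$$\log\mathbb E_{\pi'}e^{\sum_j(f_j-\mathbb Ef_j)}\le C\sum_j\|f_j\|_\infty^2.$$
By duality, the block marginals of any $\nu'$ satisfy $\sum_j\|\nu'_j-\pi'_j\|_{\rm TV}^2\le C\,\mathrm{KL}(\nu'\|\pi')$. Nonzero block probabilities under $\pi'$ are at least $c$, so
$$\sum_j\mathrm{KL}(\nu_j'\|\pi_j')\le C\,\mathrm{KL}(\nu'\|\pi').$$

Reveal each block independently at rate $1$. The last inequality says that the expected conditional entropy decays at rate at most $C$. After a constant time $s$, a constant fraction of it remains. The conditional measure is then a product over connected clusters of unrevealed blocks.

On a cluster with $k$ vertices, $\operatorname{Ent}f\le C^k\mathcal D(f)$. Indeed, its states have probability at least $C^{-k}$ and are connected by single-site moves. Canonical paths and the standard comparisons between entropy and variance [DS] give
$$\operatorname{Ent}f\le Ck\operatorname{Var}\sqrt f\le C^k\sum_v\mathbb E\operatorname{Var}(\sqrt f\mid\sigma_{V\setminus v})\le C^k\mathcal D(f).$$

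The unrevealed blocks form site percolation with parameter $e^{-s}$ on a bounded-degree graph, independently of $\sigma$. For a large constant $s$, the expectation of $C^{|\text{cluster of }v|}$ is bounded uniformly in $v$. Applying (4.1) vertex by vertex gives $\operatorname{Ent}_\pi f\le C\mathcal D_\pi(f)$. This proves Theorem 4.1. ∎

## 5. Through the critical point

We may assume that $n$ is large, since the cluster bound above handles bounded $n$. In this section $\delta$ may have either sign.

Let $(A_i)$ be distinct events, each prescribing the spins at a vertex or on an edge. Put $X=(1_{A_i})_i$. We control $X$ through its response to finite fields. That idea is also used in [JLY, P] to prove $O(\sqrt n)$ spectral independence.

**Lemma 5.1.** *Let $\max(\delta_-,n^{-1/2})\le t\le1/2$. For every $\nu$, with $H=\mathrm{KL}(\nu\|\mu)$,*
$$|\mathbb E_\nu X-\mathbb E_\mu X|^2\le C\min\{tn+H/t,\ ntH\}.$$

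*Proof.* Let $\mu_v\propto\mu\, e^{v\cdot X}$, where $\|v\|_\infty\le1$. Take $U=\varnothing$. Weitz's recursion for $\mu_v$ has the same trees as for $\mu$, and its messages stay in a fixed compact interval. They satisfy the recursion of $\mu$ with error at most $C\sum_{i:\,A_i\text{ involves }u}|v_i|$ at nodes labelled $u$.

Each $\mu_v(A_i)$ is a product of at most two conditional marginals. It is therefore a Lipschitz function of boundedly many nearby root messages and coordinates of $v$.

At most $\Delta d^{k-1}$ non-backtracking walks of length $k\ge1$ end at a given vertex. So the sum of $Q^k\mathcal E^2(o)$ over all the roots involved is at most $C|v|^2$. Lemma 2.2 and Minkowski's inequality give
$$|\mathbb E_{\mu_v}X-\mathbb E_\mu X|\le C(\sqrt{tn}+|v|/t).$$
Integrating along the segment from $0$ to $v$,
$$\log\mathbb E_\mu e^{v\cdot(X-\mathbb EX)}\le C(t^2n+|v|^2/t).\tag{5.1}$$
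This extends to all $v$, because coordinates with $|v_i|>1$ contribute at most $|v|^2$ to the exponent. Duality gives the first bound.

For the second, put $M=t^2n\ge1$. Apply (5.1) to $Mv$ and use Jensen's inequality. The left side of (5.1) is then at most $C(1+nt|v|^2)$. Thus every unit linear form in $X-\mathbb EX$ has sub-Gaussian tails at scale $\sqrt{nt}$. Since it is centred, the bound improves to $Cnt|v|^2$. Apply duality again. ∎

**Proof of Theorem 1.1.** We use the edge-tilting localization of [CJMYZ], which extends the field dynamics of [CFYZ]. For each edge take two events: the patterns $01,10$ in case (A), and $00,11$ in case (F). Reveal each event that occurs, independently at rate $1$.

At time $s$, the posterior is the system heated for time $s$, with the endpoints of revealed edges pinned. By (2.2), its slack is at least $\delta+cs$ for $s$ up to a small constant. Let $H(s)$ be the expected conditional entropy of $f=d\nu/d\mu$, and let $H=H(0)$. Theorem 4.1 and (4.1) give
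$$H(s)\le\frac C{\delta+cs}\,\mathcal D_\mu(f)\qquad\text{when }\delta+cs>0.\tag{5.2}$$

Given the current observation $Y$, an unrevealed event $A_i$ is revealed at rate $\nu_Y(A_i)$ under $\nu$ and at rate $\mu_Y(A_i)$ under $\mu$. Hence
$$-H'(s)=\mathbb E_\nu\sum_i\mathsf d\big(\nu_Y(A_i),\mu_Y(A_i)\big).$$
We have $\mathsf d(x,x')\le(x-x')^2/x'$, and each $\mu_Y(A_i)$ is either $0$ or at least $c$. Lemma 5.1 therefore gives, for $\tau\le t\le1/2$,
$$-H'(s)\le C\min\{tn+H(s)/t,\ ntH(s)\}.\tag{5.3}$$

If $\delta\ge n^{-1/2}$, then (1.1) is Theorem 4.1. Otherwise take $t=\tau$, and take $s=C\tau$ so that $\delta+cs\ge\tau$. The second bound in (5.3) gives $H\le e^{Cn\tau^2}H(s)$. In this case $n\tau^2\le1+n\delta_-^2$, so (5.2) proves (1.1).

To remove the logarithm at criticality, we prove a stronger inequality for large entropy. Note that $H\le Cn$ always. Suppose $H\ge C_1n\tau^2$, with $C_1$ large. Use the first bound in (5.3) with $t=c\sqrt{H/n}$. It gives $-H'(s)\le C\sqrt{nH}$.

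At $s=c'\sqrt{H/n}$, with $c'$ small, we thus have $H(s)\ge H/2$. For large $C_1$ we also have $\delta+cs\ge cs/2$. So (5.2) yields
$$\mathcal D_\mu(f)\ge c\,H^{3/2}/\sqrt n\qquad\text{whenever }H\ge C_1n\tau^2.\tag{5.4}$$

By convexity, one Glauber step decreases the divergence from $\mu$ by at least $\mathcal D_\mu(f)/n$. By (5.4), halving it from a level $H\ge 2C_1n\tau^2$ takes $O(n^{3/2}/\sqrt H)$ steps. These times form a geometric series with sum $O(n/\tau)$.

From level $2C_1n\tau^2$, inequality (1.1) brings the divergence below $1/8$ in a further $O((n/\tau)e^{Cn\delta_-^2}\log(2n\tau^2))$ steps. Pinsker's inequality proves (1.2). ∎

## 6. Proof of Corollary 1.2

The upper bounds are Theorem 1.1. For the lower bounds we use a known result. For every large even $k$, there is a $k$-vertex graph of maximum degree at most $\Delta$ whose critical influence matrix has an eigenvalue at least $c\sqrt k$. This is [JLY, Theorem 1.10] for the hard-core model, and [CCYZ, Theorem 5.2 and Corollary 5.3] for the Ising model.

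The marginals are bounded away from $0$ and $1$, so some unit vector $u$ has $\operatorname{Var}(u\cdot\sigma)\ge c\sqrt k$. Using $u\cdot\sigma$ as a test function for the spectral gap gives the known lower bound in part 1.

For part 2, take an even $k\asymp\delta^{-2}$ with $k\le\delta^{-2}$. Start from the critical system on this graph, and run the revealing process for time $s\asymp\delta$, until the slack is $\delta$. For the hard-core model, reveal the events $\{\sigma_v=1\}$ instead. This replaces $\lambda$ by $\lambda e^{-s}$, and (5.3) holds with the same proof.

By (5.3) with $t=k^{-1/2}$, a constant fraction of the entropy of every function survives. Linearizing about constant functions gives the same statement for variance. So some pinned system with slack $\delta$ has $\operatorname{Var}(u\cdot\sigma)\ge c/\delta$. Its Glauber dynamics, run at rate one per site, has spectral gap $g_0\le C\delta$.

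Choose a corresponding eigenfunction $\varphi$ and a state $x_0$ with $\varphi(x_0)=\|\varphi\|_\infty=1$. Take $M=\lfloor n/k\rfloor$ disjoint copies, padded with pinned isolated vertices, and start each copy at $x_0$. After $j$ steps, the sum of the $M$ copies of $\varphi$ has mean $M(1-g_0/n)^j$. Its variance is at most $M$, because a product of two copies has eigenvalue $1-2g_0/n\le(1-g_0/n)^2$.

In equilibrium the sum has mean $0$ and variance at most $M$. Chebyshev's inequality, together with the general bound $t_{\rm mix}\ge cn/g_0$, gives
$$t_{\rm mix}\ge c\,(n/g_0)\log(2M)\ge c'(n/\delta)\log(2n\delta^2).\qquad∎$$
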